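\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Triangle removal for polynomial patterns]{A correspondence between polynomial configurations and hypergraphs, and the triangle removal lemma for polynomial patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

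\begin{abstract}
We prove a removal lemma for every three-point polynomial pattern $x+P_1(y)$, $x+P_2(y)$, $x+P_3(y)$ in $\F_p^d$, with no hypothesis on the polynomial maps or the dimension. For large $p$ the constant does not depend on the pattern: up to a polynomial rescaling it is the constant in the triangle removal lemma, which is the simplest special case. The same holds for nondegenerate patterns with any number of points, with the constant of the hypergraph removal lemma. The proof constructs a hypergraph from the limiting distribution of the pattern, using normal subgroups of a nilpotent Lie group as vertex sets.
\end{abstract}

\maketitle

\section{Introduction}

A density theorem in additive combinatorics is often a consequence of a stronger statement about removal. The density theorem says that a large set contains many copies of a pattern. The removal statement says that whenever the copies are few, a few deletions destroy all of them. The prototype is the \emph{triangle removal lemma} of Ruzsa and Szemer\'edi \cite{rs}, which contains Roth's theorem and the corners theorem. Its extension to hypergraphs \cite{gowers}, \cite{nrs}, \cite{rsk} gives the multidimensional Szemer\'edi theorem, and also the removal lemma for systems of linear equations that was conjectured by Green \cite{green}; see \cite{ksv}, \cite{shapira}, \cite{vena}. These deductions rest on a linear change of variables, after which each point of the pattern ignores some of the variables.

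For polynomial patterns no such change of variables is available. The density theorem is due to Bergelson and Leibman \cite{bl}, and over finite fields to Bergelson, Leibman and McCutcheon \cite{blm}. At the end of his paper on the infinitary proof of hypergraph removal, Tao \cite{tao} noted that the hypergraph method had not reached this theorem, and raised the question of whether there is a real obstacle. Much has since been learned about polynomial patterns whose count can be compared with a linear count; see for instance \cite{peluse}, \cite{kuca}, \cite{kkl}. In general that comparison is false, even for three points (Example \ref{parabola}).

In this paper we show that removal holds nonetheless for \emph{all} three-point patterns over prime fields (Theorem \ref{main}). Let $P_1,P_2,P_3:\F_p^m\to\F_p^d$ be arbitrary polynomial maps of bounded degree, with $p$ large. If $A_1\times A_2\times A_3$ contains at most a proportion $\delta$ of the triples $(x+P_i(y))_{i=1}^3$, then one can delete $\eps p^d$ points from each $A_i$ so that none remains. Here $\delta$ depends only on $\eps$, and is essentially the constant in the triangle removal lemma. We prove the same for $k$-point patterns in which the difference of any two points spans the space (Theorem \ref{nondeg}). We do not obtain the removal lemma for all patterns with four or more points, and we do not treat the integers; see Remark \ref{open}.

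The proof has two parts. In Sections \ref{control} and \ref{factors} we show that a three-point count sees only two kinds of structure: functions shared by two of the points, which play the role of vertices, and nilsequences. This part uses Bergelson's PET induction \cite{pet}, the dual--difference interchange of Peluse and Prendiville \cite{pp}, and a variant of the seminorm smoothing of Frantzikinakis and Kuca \cite{fk} (see also \cite{kuca}, \cite{kkl}, \cite{hs}). In Sections \ref{model} and \ref{final} we show that this structured model does have the form of a hypergraph, although the original pattern does not. The change of variables missing over $\F_p$ exists on the limiting nilmanifold, and it costs nothing in the constants, whatever the dimension of that nilmanifold. The hypergraph removal lemma can then be applied as a black box.

\section{Motivation: removal as a change of measure}

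We use the removal lemma in the following form.

\begin{theorem}[Hypergraph removal lemma]\label{hrl}\cite{gowers}, \cite{nrs}, \cite{rsk}, \cite{tao}
For $k\ge2$ and $\eps>0$ there is $\delta_k(\eps)>0$ with the following property. Let $E_1,\dots,E_k\subseteq[n]^k$, where $E_i$ does not depend on the $i$th coordinate, and suppose that $|\bigcap_iE_i|\le\delta_k(\eps)n^k$. Then $\bigcap_iE_i\subseteq\bigcup_iR_i$, where $R_i$ does not depend on the $i$th coordinate and $|R_i|\le\eps n^k$.
\end{theorem}

The case $k=3$ is the triangle removal lemma. As stressed in \cite[Appendix B]{tao}, the conclusion is powerful because it survives a singular change of measure. Here is the version of this principle that we need; a similar formulation is in \cite{lim}.

Let $\PP$ be the product measure on a product $W_*\times W_1\times\dots\times W_k$ of probability spaces, with $W_1,\dots,W_k$ atomless. An \emph{$i$-face event} is an event that does not depend on the $W_i$ coordinate.

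\begin{lemma}[Change of measure]\label{change}
Let $K\ge1$, and let $\QQ$ be a probability measure such that
$$\QQ(E)\le K\PP(E)+\frac1{8(2k+1)}$$
for all face events $E$. If $E_i$ are $i$-face events with $\QQ(\bigcap_iE_i)\ge1/2$, then
$$\PP\Big(\bigcap_iE_i\Big)\ge\frac1{4K}\,\delta_k\Big(\frac1{8kK}\Big).$$
\end{lemma}

\begin{proof}
Put $\delta=\delta_k(1/8kK)$ and let $\tau>0$. Choose a finite partition of $W_*$, and partitions of each $W_j$ into $n$ cells of equal measure, so that each $E_i$ is within $\PP$-measure $\tau$ of an $i$-face event $E_i'$ that is a union of product cells. Call a cell of $W_*$ \emph{rich} if the slice of $\bigcap_iE_i'$ over it has density greater than $\delta$, and let $R_*$ be the event of lying over a rich cell. Applying Theorem \ref{hrl} over the other cells, we obtain
$$\bigcap_iE_i\subseteq R_*\cup\bigcup_iR_i\cup\bigcup_i(E_i\setminus E_i'),$$
where the $R_i$ are face events with $\PP(R_i)\le1/8kK$. All $2k+1$ sets on the right are face events, so $\frac12\le K\PP(R_*)+\frac18+kK\tau+\frac18$. Since $\PP(\bigcap_iE_i)\ge\delta\PP(R_*)-k\tau$, the claim follows on letting $\tau\to0$.
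\end{proof}

The next example shows why one cannot simply compare a polynomial pattern with the linear pattern that contains it. Write $e(a)=e^{2\pi ia/p}$.

\begin{example}\label{parabola}
Consider the triangles with vertices $w_j=(a_j,b_j)\in\F_p^2$, $j\in\Z/3\Z$, for which $w_1+w_2+w_3$ lies on the parabola $\{(y,y^2)\}$. The product of the three edge weights $e(2a_ja_{j+1}+a_j^2-b_j)$ equals $1$ on all such triangles. Its average over all triangles is $0$, and each weight is quasirandom.
\end{example}

\section{The removal lemmas for polynomial patterns}

A \emph{pattern} in a vector space $X$ over a field $F$ is a tuple of polynomial maps $P_1,\dots,P_k:F^m\to X$. We write
$$\pi_i(x,y)=x+P_i(y),\qquad\Lambda(f_1,\dots,f_k)=\E_{x,y}\prod_if_i(\pi_i(x,y)),$$
and identify sets with their indicator functions. Let $H_{ij}\le X$ be the span of the non-constant coefficients of $P_i-P_j$. The pattern is \emph{nondegenerate} if $H_{ij}=X$ for all $i\ne j$. A \emph{copy} of the pattern in $(A_1,\dots,A_k)$ is a pair $(x,y)$ with $\pi_i(x,y)\in A_i$ for all $i$. No value of $y$ is excluded.

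\begin{theorem}[Triangle removal for polynomial patterns]\label{main}
Let $0<\eps\le1$ and $m,D\ge1$, and let $p\ge p_0(\eps,m,D)$ be prime. Let $d\ge1$, and let $P_1,P_2,P_3:\F_p^m\to\F_p^d$ be any polynomial maps of degree at most $D$. If $A_1,A_2,A_3\subseteq\F_p^d$ satisfy
$$\Lambda(A_1,A_2,A_3)\le(\eps/24)^5\,\delta_3(\eps/48),$$
then all copies can be destroyed by deleting at most $\eps p^d$ points from each $A_i$.
\end{theorem}

The pattern $(0,0),(y,0),(0,y)$ in $\F_p^2$ is exactly the triangle in a tripartite graph with parts of size $p$. Thus, up to the rescaling, no three-point polynomial pattern has a worse constant than the triangle. By Fox's theorem \cite{fox}, the reciprocal of the constant is at most a tower of height $O(\log(2/\eps))$.

\begin{theorem}[Removal for nondegenerate patterns]\label{nondeg}
Let $k\ge2$ and $p\ge p_0(\eps,k,d,m,D)$. The same conclusion holds for every nondegenerate pattern $P_1,\dots,P_k:\F_p^m\to\F_p^d$ of degree at most $D$, provided that
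$$\Lambda(A_1,\dots,A_k)\le(\eps/4k)^{k+1}\,\delta_k(\eps/8k).$$
\end{theorem}

All three-point patterns with given $m$ and $D$ can be reduced to a single one.

\begin{definition}[Universal triangle]\label{universal}
Let $\gamma:F^m\to V=F^M$ list the monomials of degrees $1,\dots,D$. Let $X=\{(x^1,x^2,x^3)\in V^3:x^1+x^2+x^3=0\}$, and put $P_i(y)=\gamma(y)(e_3-e_i)$. With $w=x+\gamma(y)e_3$, the pairs $(x,y)$ correspond to the solutions of
$$w_1+w_2+w_3=\gamma(y).$$
The point $\pi_i=w-\gamma(y)e_i$ has $j$th coordinate $w_j$ for $j\ne i$, and is determined by these two coordinates. If $\{i,j,l\}=\{1,2,3\}$ then $H_{jl}=U_i:=\{x\in X:x^i=0\}$.
\end{definition}

We shall deduce both theorems from the following infinitary statement. From now on $F$ is an ultraproduct of prime fields of size tending to infinity; the conventions are in Appendix \ref{review}. A probability measure $\nu$ on the pairs $(x,y)$ is \emph{$K$-spread} if each $(\pi_i)_*\nu$ is at most $K$ times the uniform measure.

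\begin{theorem}[Infinitary version]\label{infinitary}
Consider a nondegenerate pattern with $k\ge2$, or a universal triangle, over $F$. Let $A_i$ be internal sets, and suppose that the copies in $(A_1,\dots,A_k)$ support an internal $K$-spread probability measure, with $K$ standard. Then
$$\Lambda(A_1,\dots,A_k)\ge k\,c_k(K),\qquad c_k(K):=(4kK)^{-k-1}\delta_k(1/8kK).$$
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{nondeg} assuming Theorem \ref{infinitary}]
By taking an ultraproduct of counterexamples, we see that for these two kinds of pattern over $\F_p$, with $p$ large, a $K$-spread measure on the copies forces $\Lambda>c_k(K)$.

Take a maximal family of copies on which every $\pi_i$ is injective. Deleting their $i$th points from $A_i$, for each $i$, destroys all copies. So we may assume that the family has more than $\eps p^d$ members. The uniform measure $\nu$ on it is then $K$-spread with $K=1/\eps$. This proves Theorem \ref{nondeg}.

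For Theorem \ref{main}, write $P_i=c_i+M_i\gamma$ with $M_i:V\to\F_p^d$ linear. Given $(x,y)$, choose $w$ uniformly subject to $\sum_jw_j=\gamma(y)$, and put $z=x+\sum_jM_jw_j$. Then
$$x+P_i(y)=z+c_i+\sum_{j\ne i}(M_i-M_j)w_j.$$
For each $z$ this formula pulls $A_i$ back to a set $A_i^z$ for the universal triangle, and $\Lambda(A_1,A_2,A_3)=\E_z\Lambda(A_1^z,A_2^z,A_3^z)$.

Now let $(x,y)$ have law $\nu$. The pair $(w_j)_{j\ne i}$ is uniform and independent of $(x,y)$, so $(z,(w_j)_{j\ne i})$ has density at most $K$ with respect to the uniform measure. In particular so does $z$, and hence the density of $z$ is at least $1/2$ on a proportion at least $1/2K$ of $\F_p^d$. Conditioning on such a $z$ gives a $2K$-spread measure on the copies in $(A_1^z,A_2^z,A_3^z)$. Therefore
$$\Lambda(A_1,A_2,A_3)>c_3(2K)/2K\ge(\eps/24)^5\delta_3(\eps/48),$$
contrary to the hypothesis.
\end{proof}

\section{Control by box norms}\label{control}

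In this section the pattern over $F$ is arbitrary. Call a tuple $(f_1,\dots,f_k)$ \emph{active} if $\Lambda(f_1,\dots,f_k)\ne0$. Its $i$th \emph{dual function} is
$$\D_i(x)=\E_y\prod_{j\ne i}f_j(x+P_j(y)-P_i(y)),$$
so that $\Lambda=\E f_i\D_i$. We begin with a form of PET induction.

\begin{lemma}\label{pet}
Let $L\le X$, and let $Q_1,\dots,Q_r:F\to X$, $r\ge1$, be non-constant polynomials whose leading coefficients lie outside $L$. If $\E_{x,t}f(x)\prod_jg_j(x+Q_j(t))\ne0$, then $\|f\|_{Fv_1,\dots,Fv_s}>0$ for some $v_1,\dots,v_s\notin L$.
\end{lemma}

\begin{proof}
Merge the factors whose polynomials differ by constants, and let $n$ be the largest degree. Suppose that $n=1$, with leading coefficients $v_j$. Substitute $t=t_1+\dots+t_r$ and shift $x$ by $-\sum_jt_jv_j$. The $j$th factor no longer depends on $t_j$, so \eqref{boxcs} gives the claim.

Suppose that $n\ge2$, and pick a member $R$ of degree $n$. Let $\mathcal Q=\{0,Q_1,\dots,Q_r\}$, and let $w_e$ be the number of distinct leading coefficients among the polynomials $Q-R$, $Q\in\mathcal Q$, that have degree $e$. We induct on $(n,w_n,\dots,w_1)$ in lexicographic order.

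Shift $x$ by $-R(t)$, eliminate the factor belonging to $R$ by Cauchy--Schwarz, and shift back. For a set of $h$ of positive measure we obtain a non-zero average with the polynomials
$$Q(t)\quad\text{and}\quad Q(t+h)-R(t+h)+R(t)\qquad(Q\in\mathcal Q\setminus\{R\}),$$
in which $f$ is still attached to the zero polynomial. Each polynomial of the second kind is non-constant. If $q$ and $\rho$ are the leading coefficients of $Q$ and $R$, its leading coefficient is $q$, $-nh\rho$ or $q-nh\rho$. By avoiding finitely many values of $h$ we ensure that all of these lie outside $L$.

If no new polynomial has degree $n$, we are done by induction. Otherwise choose one of degree $n$, say $R'$, that minimises $e=\deg(R'-R)\ge1$. The differences between the new polynomials and $R$ have the same leading terms as before, and all have degree at least $e$. Measuring from $R'$ instead of $R$ therefore preserves $w_{e'}$ for $e'>e$ and lowers $w_e$ by one. This closes the induction.
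\end{proof}

The next lemma lets us replace one direction in a box norm while leaving the others alone. The notation $\tilde f$, $\square$ and $\|\cdot\|_{A;C}$ is defined in Appendix \ref{review}.

\begin{lemma}[Interchange]\label{inter}
Let $A$ be a list of subspaces of $X$, possibly empty, and let $B\le X$.
\begin{itemize}
\item[(i)] If $\|G\|_{A,B}>0$, there are a cylinder function $\beta$ and a function $u(x,t)$, invariant under translation of $x$ by $B$, such that $\E\,\tilde G\beta\bar u\ne0$ and $\|u\|_{A;C}\le\|G\|_{A,C}$ for every non-empty list $C$.
\item[(ii)] If $\E\,\tilde\D_i\beta\bar u\ne0$ for a cylinder function $\beta$ and some $u$, then for a set of $(t,t')$ of positive measure the tuple with $\square_{t,t'}\bar u$ in position $i$ and $\square_{t,t'}\tilde f_j$ in the positions $j\ne i$ is active.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $|G|\le1$, and fix $t'$ so that $\E_t\|\square_{t,t'}\tilde G\|_B^2>0$. As a function of $(x,t)$ we have $\square_{t,t'}\tilde G=\tilde G\beta$ for a cylinder function $\beta$, so $\E_B(\tilde G\beta)\ne0$. Each factor of $\beta$ is an average of two functions of modulus one, so we may assume that the factors have modulus one. Put $u=\E_B(\tilde G\beta)$. Then $\E\,\tilde G\beta\bar u=\|u\|_2^2>0$. Since $\square_{t,t'}\beta=1$, the triangle inequality gives $\|u\|_{A;C}\le\|\tilde G\beta\|_{A;C}=\|G\|_{A,C}$. This proves (i).

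For (ii), expand $\D_i$ and apply \eqref{boxcs} in $t$ with $(x,y)$ fixed. The right-hand side is the average over $(t,t')$ of $\Lambda$ on the stated tuple.
\end{proof}

\begin{proposition}\label{rough}
Let $\mathbf H$ be a non-empty list that contains all the $H_{ab}$, $a\ne b$. In an active tuple, every $f_j$ has $\|f_j\|_{\mathbf H^{\times s}}>0$ for some $s$.
\end{proposition}

\begin{proof}
We prove this for tuples in which $f_j$ is invariant under a given subspace $L_j$, by induction on $k$ and then on $\sum_j\operatorname{codim}L_j$. The case $k=1$ is clear.

We first record a consequence of the induction on $k$:
\begin{equation}\label{transfer}
\|\D_i\|_{\mathbf H^{\times s}}>0\ \text{for some }s\quad\Longrightarrow\quad\text{the conclusion holds for all }j\ne i.
\end{equation}
Indeed, apply Lemma \ref{inter} with $A=\mathbf H^{\times s}$ and $B=X$. The function in position $i$ is now constant and can be dropped. The induction hypothesis then applies to the functions $\square_{t,t'}\tilde f_j$, and \eqref{countable} gives the claim.

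Suppose that $H_{ab}\subseteq L_a\cap L_b$ for some $a\ne b$. Then $\|f_a\|_{H_{ab}}=\|f_a\|_2>0$, and likewise for $f_b$. Moreover $f_a(x+P_a(y))$ is a function of $x+P_b(y)$, so the two factors can be merged. The induction on $k$ handles the other functions.

Otherwise choose $i$ with $\dim L_i$ minimal. The tuple remains active when $f_i$ is replaced by $G=\overline{\E_{L_i}\D_i}$. Restrict $y$ to a line $a+tb$, and put $Q_j(t)=(P_j-P_i)(a+tb)$. We modify these polynomials without changing the average. If $L_j\ne L_i$, we add $t^Nv$ to $Q_j$, where $v\in L_j\setminus L_i$ and $N$ is large. If $L_j=L_i$, we project $Q_j$ along $L_i$ to a complement of $L_i$. In the second case $H_{ij}\not\subseteq L_i$, so the projection is non-constant for almost every line.

Thus Lemma \ref{pet} applies on some line. With $B_l=L_i+Fv_l$ it gives
$$\|\D_i\|_{B_1,\dots,B_r}\ge\|G\|_{B_1,\dots,B_r}>0,\qquad B_l\supsetneq L_i.$$
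We remove the $B_l$ one at a time. If $\|\D_i\|_{A,B_l}>0$, Lemma \ref{inter} produces active tuples that are $B_l$-invariant in position $i$ and $L_j$-invariant in the other positions. By the inner induction and \eqref{countable},
$$\|\D_i\|_{A,\mathbf H^{\times s}}\ge\|u\|_{A;\mathbf H^{\times s}}>0$$
for some $s$. After $r$ steps we may apply \eqref{transfer}, which proves the conclusion for all $j\ne i$.

Finally, pick $j\ne i$ and apply what has just been proved to the active tuple in which $f_j$ is replaced by $\overline{\E_{L_j}\D_j}$. This gives $\|\D_j\|_{\mathbf H^{\times s}}>0$. Now \eqref{transfer}, with $j$ in place of $i$, gives the conclusion for $f_i$.
\end{proof}

\section{The characteristic factors}\label{factors}

Let $\N(X)$ be the $\sigma$-algebra generated by the periodic nil-orbits on $X$ (Definition \ref{nilorbit}). For a nondegenerate pattern put $\A_i=\N(X)$. For the universal triangle let $\A_i$ be generated by $\N(X)$ and the internal functions of a single coordinate $x^j$, $j\ne i$.

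\begin{proposition}[Characteristic factors]\label{char}
In both cases,
$$\Lambda(f_1,\dots,f_k)=\Lambda\big(\E(f_1|\A_1),\dots,\E(f_k|\A_k)\big).$$
\end{proposition}

For nondegenerate patterns this is immediate from Proposition \ref{rough} and Lemma \ref{inverse}. For the rest of the section we consider the universal triangle. We need two lemmas. The first is a qualitative form of inverse theorems of Mili\'cevi\'c \cite{milicevic} and Leng \cite{leng}. As we do not need the sharp degree, a short argument in the spirit of concatenation \cite{tz} is enough.

\begin{lemma}\label{cyl}
If $\|f\|_{U_2,U_3,X^{\times s}}>0$, then $\E(f|\A_1)\ne0$.
\end{lemma}

\begin{proof}
We start with a general observation. Let $H,J,J'$ be subspaces with $H+J=H+J'=:H^+$. Let $\Phi=\phi\phi'$, where $\phi$ is $J$-invariant, $\phi'$ is $J'$-invariant, and both are bounded by $1$. Take Fourier transforms on a coset of $H^+$. The transforms of $\phi$ and $\phi'$ are supported on $J^\perp$ and $J'^\perp$, each of which meets $H^\perp$ trivially. So the relation $\theta+\theta'\in H^\perp$ is a partial matching between the two supports, and $\sum_{\theta\in H^\perp}|\hat\Phi(\theta)|\le1$ by Cauchy--Schwarz. Hence $\sum_{\theta\in H^\perp}|\hat\Phi(\theta)|^2\le\max|\hat\Phi|$. Averaging over cosets gives $\|\Phi\|_H^2\le\|\Phi\|_{H^+,H^+}$. Multiplicative derivatives of $\Phi$ have the same form as $\Phi$, so for every list $A$,
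$$\|\Phi\|_{A,H}>0\quad\Longrightarrow\quad\|\Phi\|_{A,H^+,H^+}>0.$$

Identify $X$ with $V^2$ through $(x^2,x^3)$, and put
$$\Phi(a,a',b,b')=f(a,b)\overline{f(a',b)f(a,b')}f(a',b').$$
The hypothesis says that $\|\Phi\|_{H^{\times s}}>0$ for $H=\{(h,h,h',h'):h,h'\in V\}$. Apply the observation to every copy of $H$, with $J,J'$ the $a'$ and $a$ axes. Then apply it to every resulting subspace, with the $b'$ and $b$ axes. This gives $\|\Phi\|_{(V^4)^{\times4s}}>0$. Shrink each subspace to the $(a,b)$ plane and fix a suitable $(a',b')$. We find that $f(a,b)\overline{f(a',b)f(a,b')}$ has a positive Gowers norm in $(a,b)$, and Lemma \ref{inverse} completes the proof.
\end{proof}

The second lemma says that a function of the remaining coordinate $x^i$ matters in position $i$ only if it has arithmetic structure.

\begin{lemma}\label{foreign}
If $(f_1,f_2,f_3)$ is active and $f_i$ is $U_i$-invariant, then $\|f_i\|_{X^{\times s}}>0$ for some $s$.
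\end{lemma}

\begin{proof}
Take $i=1$, so that $f_1(\pi_1)=a(w_1-\gamma(y))$ for a function $a$ on $V$. For fixed $w_1$, the average of $f_2f_3$ over $w_2+w_3=\gamma(y)-w_1$ is a convolution evaluated at $\gamma(y)-w_1$. Its Fourier coefficients are bounded in $\ell^1$. Hence there are frequencies $\theta(w_1)$ with
$$\E_{w_1}\big|\E_y\,a(w_1-\gamma(y))\,e(\theta(w_1)\cdot\gamma(y))\big|>0.$$
Bound the inner average by the Gowers norm of order $D+1$ in $y$. The phase disappears, and we get
$$\E_{w_1,y,h}\prod_{\omega\in\{0,1\}^{D+1}}\mathcal C^{|\omega|}a\big(w_1-\gamma(y+\omega\cdot h)\big)>0.$$
This is a pattern in $V$ with parameters $(y,h)$. It is nondegenerate, because $(y+\omega\cdot h,y+\omega'\cdot h)$ ranges over all pairs when $\omega\ne\omega'$. By Proposition \ref{rough}, $a$ has a positive Gowers norm, and therefore so does $f_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{char}]
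We first lower the multiplicities in Proposition \ref{rough}. We claim that for any list $A$ and any $j\ne i$,
\begin{equation}\label{move}
\|\D_i\|_{A,U_i^{\times r}}>0\quad\Longrightarrow\quad\|f_j\|_{A,U_i,X^{\times s}}>0\ \text{for some }s.
\end{equation}
By Lemmas \ref{inter} and \ref{foreign} and \eqref{countable}, we can replace the copies of $U_i$ by copies of $X$, one at a time. So $\|\D_i\|_{A,X^{\times s}}>0$. Apply Lemma \ref{inter} once more, with this list and $B=X$. For a set of $(t,t')$ of positive measure, the two-point average of the functions $\square_{t,t'}\tilde f_j$, $j\ne i$, is non-zero. On the other hand, if $Q$ is the difference of the two remaining polynomials, then
$$|\E_{x,y}\,g(x)g'(x+Q(y))|\le\|g\|_{U_i}\|g'\|_{U_i}.$$
This follows from Parseval's identity, since by Weyl's inequality $\E_ye(\theta\cdot Q(y))$ is uniformly infinitesimal for $\theta\notin U_i^\perp$. The claim \eqref{move} follows.

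An active tuple remains active when $f_i$ is replaced by $\overline{\D_i}$. So a positivity statement that holds for $f_i$ in all active tuples also holds for $\D_i$. Start from Proposition \ref{rough} and apply \eqref{move} with $(i,j)=(1,2),(2,3),(3,1)$ in turn. We conclude that every active tuple satisfies
\begin{equation}\label{three}
\|f_1\|_{U_1,U_2,U_3,X^{\times s}}>0\quad\text{for some }s.
\end{equation}

It remains to dispose of $U_1$. By symmetry it suffices to show that $G=\D_1-\E(\D_1|\A_1)$ vanishes. Suppose not. Then $(\bar G,f_2,f_3)$ is active, so \eqref{three} gives $\|G\|_{A,U_1}>0$ with $A=(U_2,U_3,X^{\times s})$. Take $\beta$ and $u$ from Lemma \ref{inter}(i). By Lemma \ref{cyl},
\begin{equation}\label{zero}
\|u\|_{A;X^{\times s'}}\le\|G\|_{A,X^{\times s'}}=0\quad\text{for all }s'.
\end{equation}
In view of Lemmas \ref{inter}(ii) and \ref{foreign}, this forces $\E\,\tilde\D_1\beta\bar u=0$. As $\E\,\tilde G\beta\bar u\ne0$, approximation of $\E(\D_1|\A_1)$ gives $\E\,\tilde g\beta\bar u\ne0$ for some $g(x)=a_2(x^2)a_3(x^3)\psi(x)$, where $\psi$ is a continuous function of a periodic nil-orbit.

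The function $a_j(x^j)$ is $U_j$-invariant, and $U_2,U_3$ belong to $A$. So $\tilde a_2\tilde a_3$ can be absorbed into the cylinder function. By \eqref{boxcs}, $\square_{t,t'}u$ correlates with $\square_{t,t'}\tilde\psi$ for a set of $(t,t')$ of positive measure. The latter function is $\N(X)$-measurable, so Lemma \ref{inverse} and \eqref{countable} contradict \eqref{zero}.
\end{proof}

We also need the vertices to be independent once the nilsequences are known.

\begin{lemma}\label{indep}
Let $\psi$ be a continuous function of a periodic nil-orbit on $X\times F^m$, and let $a_1,a_2,a_3$ be functions on $V$. Then $\E_{x,y}\,\psi(x,y)\prod_ja_j(w_j)$ is unchanged when each $a_j$ is replaced by $\E(a_j|\N(V))$.
\end{lemma}

\begin{proof}
By Lemma \ref{inverse} and multilinearity, it suffices to show that if the average is non-zero then each $a_j$ has a positive Gowers norm. Fix a suitable $y$, and absorb $\gamma(y)$ by translating $a_3$. By Lemma \ref{inverse}, $\Phi(x)=\prod_ja_j(x^j)$ has $\|\Phi\|_{X^{\times s}}>0$ for some $s$. For functions $b_l$ bounded by $1$, the Fourier transform gives $|\E_{x\in X}\prod_lb_l(x^l)|\le\|b_j\|_{V,V}$. Applying this to the $s$-fold multiplicative derivatives of $\Phi$ gives $\|a_j\|_{V^{\times(s+2)}}>0$.
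\end{proof}

\section{A correspondence between nilmanifolds and hypergraphs}\label{model}

Let $G_i/\Gamma_i$, $1\le i\le k$, be nilmanifolds. Let $Y=L\omega_*$ be a closed orbit in their product, where $L\le\prod_iG_i$ is closed and connected. We give $Y$ its $L$-invariant probability measure. Let $N_i$ be the kernel of the projection $L\to G_i$. It is a connected normal subgroup of $L$. Write $\zeta_i:Y\to Z_i=N_i\backslash Y$ for the quotient map.

\begin{lemma}\label{domain}
The space $Z_i$ is a nilmanifold, and the induced map $Z_i\to G_i/\Gamma_i$ has finite fibres. There is a probability measure $\mu_i$ on $N_i$ such that, for \emph{every} $\omega\in Y$, the map $n\mapsto n\omega$ sends $\mu_i$ to the $N_i$-invariant probability measure on $N_i\omega$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the stabiliser of $\omega_*$ in $L$, a cocompact lattice. Its image in $L/N_i$ is cocompact and lies in the discrete stabiliser of the $i$th coordinate of $\omega_*$. So it is a lattice of finite index in that stabiliser. This proves the first assertion, and shows that $N=N_i$ is rational with respect to $\Gamma$.

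Choose a Mal'cev basis $T_1,\dots,T_r$ of $N$, based on $\Gamma\cap N$ and passing through the rational subgroups $N\ge[L,N]\ge[L,[L,N]]\ge\cdots$; see \cite[Chapter 5]{cg}. Let $N^j$ be the subgroup with Lie algebra spanned by $T_j,\dots,T_r$. Then $L$ normalises $N^j$ and acts trivially on $N^j/N^{j+1}$.

The stabiliser of $g\omega_*$ in $N$ is $S=g(\Gamma\cap N)g^{-1}$. Hence the image of $S\cap N^j$ in $N^j/N^{j+1}$ is generated by $\exp T_j$, whatever $g$ is. Reducing one coordinate at a time shows that
$$\{\exp(t_1T_1)\cdots\exp(t_rT_r):0\le t_j<1\}$$
is a fundamental domain for $N/S$, for every $g$. Let $\mu_i$ be normalised Haar measure on this set.
\end{proof}

\begin{proposition}[Correspondence]\label{corr}
Given $\omega\in Y$, sample $n_j$ from $\mu_j$ independently and put $\omega_0=n_1\cdots n_k\omega$. Call $(\omega_0,(n_j)_{j\ne i})$ the $i$th face.
\begin{itemize}
\item[(i)] If $\omega$ is uniformly distributed, then $\omega_0,n_1,\dots,n_k$ are independent.
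\item[(ii)] The $i$th face determines $\zeta_i(\omega)$.
\item[(iii)] For every fixed $\omega$, the law of the $i$th face depends only on $\zeta_i(\omega)$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) is the $L$-invariance of the measure on $Y$. Write $\omega_0=an_ib\omega$, where $a$ and $b$ are products of the other $n_j$. Normality gives $N_i\omega_0=abN_i\omega$, which proves (ii). Given $a$ and $b$, the point $n_ib\omega$ has the invariant distribution on $N_ib\omega$ by Lemma \ref{domain}. Since $a$ normalises $N_i$, the point $\omega_0$ has the invariant distribution on $abN_i\omega$. This proves (iii).
\end{proof}

\begin{remark}
It matters that (iii) holds at every point, since we shall sample $\omega$ from a measure that may be singular.
\end{remark}

\section{Proof of the infinitary removal lemma}\label{final}

We now prove Theorem \ref{infinitary}. Write $\mu$ for the uniform Loeb measure, and $\nu$ for the Loeb extension of the given $K$-spread measure. The labels $\alpha_j$ and the orbits $\eta_j$ below are needed only for the universal triangle. In the nondegenerate case they are taken to be constant.

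\subsection*{Reduction to finitely many features}
Put $\sigma=1/4kK$ and $B_i=\{\E(1_{A_i}|\A_i)\ge\sigma\}$. Then $\mu(A_i\setminus B_i)\le\sigma$, so $\nu(\pi_i\in B_i\text{ for all }i)\ge3/4$. By Proposition \ref{char},
\begin{equation}\label{ab}
\Lambda(A_1,\dots,A_k)\ge\sigma^k\Lambda(B_1,\dots,B_k).
\end{equation}
Let $\tau>0$ be small in terms of $k$ and $K$. By the definition of $\A_i$, there are periodic nil-orbits $\xi_i:X\to G_i/\Gamma_i$ and internal functions $\alpha_j$ from $V$ to a finite set, such that $B_i$ is within measure $\tau$ of a set $B_i'$ defined by a Borel condition on $\xi_i(x)$ and $(\alpha_j(x^j))_{j\ne i}$. We still have $\nu(\pi_i\in B_i'\text{ for all }i)\ge1/2$.

Next choose periodic nil-orbits $\eta_j$ on $V$, and strictly positive Borel functions $q_{j,a}$ with $\sum_aq_{j,a}=1$, such that
$$\sum_{j,a}\big\|\E(1_{\alpha_j=a}|\N(V))-q_{j,a}\circ\eta_j\big\|_1\le\tau.$$
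Enlarge $\xi_i$ so that it has $\eta_j(x^j)$ as a component for each $j\ne i$.

\subsection*{The limiting distribution}
The map $\xi=(\xi_i\circ\pi_i)_{i=1}^k$ is a periodic nil-orbit on $X\times F^m$. By Lemma \ref{equi}, it is equidistributed in a closed orbit $Y=L\omega_*$ that contains \emph{all} of its values. We use the notation of Section \ref{model} for this orbit. The two copies of $\eta_j$ agree on the values of $\xi$, and hence on $Y$. So $\eta_j$ may be regarded as a function on $Y$, determined by $\zeta_i$ for each $i\ne j$.

Let $\lambda$ be the law of $(\omega,\alpha)$ when $\omega$ is uniform in $Y$ and, given $\omega$, the labels $\alpha_j$ are independent with probabilities $q_{j,a}(\eta_j(\omega))$. By Lemma \ref{indep}, for every Borel function $\varphi$ with values in $[0,1]$,
\begin{equation}\label{tv}
\Big|\int\varphi\big(\xi,(\alpha_j(w_j))_j\big)\,d\mu-\int\varphi\,d\lambda\Big|\le\tau.
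\end{equation}
Indeed the lemma gives this for continuous $\varphi$, which suffices.

We claim that $\zeta_i(\xi(x,y))$ depends only on $\pi_i(x,y)$. Fix $z\in X$. The map $y\mapsto\xi(z-P_i(y),y)$ is a periodic nil-orbit, so by Lemma \ref{equi} the closure of its range is connected. Its $i$th coordinate is constant. Its image under $\zeta_i$ is therefore a connected subset of a finite fibre of $Z_i\to G_i/\Gamma_i$, and so is a single point. This proves the claim.

Thus the data $(\zeta_i(\xi),(\alpha_j(w_j))_{j\ne i})$ form a measurable function of $\pi_i$. Their law under $\nu$ is consequently at most $K$ times their law under $\mu$.

\subsection*{The hypergraph}
Put $W_*=Y$ and $W_j=N_j\times[0,1]$. We lift a pair $(\omega,\alpha)$ to a random point of $W_*\times\prod_jW_j$ as follows. Sample $n_1,\dots,n_k$ and $\omega_0$ as in Proposition \ref{corr}. Cut $[0,1]$ into consecutive intervals of lengths $q_{j,a}(\eta_j(\omega))$, and independently choose $u_j$ uniformly from the interval with index $a=\alpha_j$. The lift is $(\omega_0,(n_j,u_j)_j)$.

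Let $\PP$ be the law of the lift when $(\omega,\alpha)$ has law $\lambda$. The $u_j$ are then uniform and independent of $\omega$, so $\PP$ is the product measure by Proposition \ref{corr}(i). Let $\QQ$ be the law of the lift of $(\xi(x,y),(\alpha_j(w_j))_j)$ when $(x,y)$ has law $\nu$. This is defined because every value of $\xi$ lies in $Y$.

By Proposition \ref{corr}(iii), the conditional probability of an $i$-face event $E$ given $(\omega,\alpha)$ is a function of $(\zeta_i(\omega),(\alpha_j)_{j\ne i})$. The comparison of laws above and \eqref{tv} therefore give
$$\QQ(E)\le K(\PP(E)+\tau).$$
By Proposition \ref{corr}(ii), the coordinates other than $W_i$ determine $\zeta_i(\omega)$, and then also $\alpha_j$ for $j\ne i$. So the condition defining $B_i'$ is an $i$-face event $E_i$, and $\QQ(\bigcap_iE_i)\ge1/2$. Lemma \ref{change} and \eqref{tv} now yield
$$\Lambda(B_1,\dots,B_k)\ge\PP\Big(\bigcap_iE_i\Big)-(k+1)\tau\ge\frac1{4K}\,\delta_k\Big(\frac1{8kK}\Big)-(k+1)\tau.$$
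The nilmanifold depends on $\tau$, but the main term does not. Letting $\tau\to0$ and using \eqref{ab} proves Theorem \ref{infinitary}. \qed

\appendix

\section{Review of box norms and nilsequences}\label{review}

\subsection*{Conventions}
We write $F={}^*\Z/p\,{}^*\Z$, where $p$ is an unbounded prime. Dimensions and degrees are standard. Functions on $F$-spaces are internal and bounded by a standard constant. Averages and norms are understood as standard parts, and ``positive measure'' refers to Loeb measure. Every bounded Loeb measurable function agrees almost everywhere with the standard part of such a function. This choice does not affect $\Lambda$ or the norms below.

\subsection*{Box norms}
Let $A=(A_1,\dots,A_r)$ be a list of subspaces of $X$, and let $t,t'$ range over $\prod_lA_l$. For $\omega\in\{0,1\}^r$, let $t^\omega$ have $l$th entry $t_l$ if $\omega_l=0$ and $t'_l$ otherwise. Write $\mathcal C$ for complex conjugation, and set
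$$\tilde f(x,t)=f(x+t_1+\dots+t_r),\qquad\square_{t,t'}u(x)=\prod_\omega\mathcal C^{|\omega|}u(x,t^\omega).$$
For $r\ge1$ the box seminorm is defined by $\|f\|_A^{2^r}=\E_{x,t,t'}\square_{t,t'}\tilde f(x)$. It is translation invariant, symmetric in the $A_l$, and at least $|\E f|$. It does not decrease when a subspace is shrunk or a new subspace is appended. For a single subspace, $\|f\|_B=\|\E_Bf\|_2$, where $\E_B$ averages over translations by $B$. We write $A^{\times s}$ for the list $A$ repeated $s$ times; thus $\|f\|_{X^{\times s}}$ is the Gowers norm $U^s$.

For a second list $C$ of length $c\ge1$, put
$$\|u\|_{A;C}^{2^{r+c}}=\E_{t,t'}\|\square_{t,t'}u\|_C^{2^c}.$$
This is a box seminorm on $X\times\prod_lA_l$, and $\|\tilde f\|_{A;C}=\|f\|_{A,C}$. Suppose that, for each $(t,t')$ in a set of positive measure, $\|\square_{t,t'}u\|_{C^{\times s}}>0$ for some $s$. Then countable additivity gives
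\begin{equation}\label{countable}
\|u\|_{A;C^{\times s}}>0\quad\text{for some }s.
\end{equation}

A \emph{cylinder function} is a product $\beta=\beta_1\cdots\beta_r$, where $|\beta_l|\le1$ and $\beta_l(x,t)$ does not depend on $t_l$. Repeated use of Cauchy--Schwarz gives
\begin{equation}\label{boxcs}
|\E_{x,t}\,u\beta|^{2^r}\le|\E_{x,t,t'}\square_{t,t'}u(x)|.
\end{equation}
Here $x$ may stand for any collection of further variables.

\subsection*{Periodic nil-orbits}
A nilmanifold is a quotient $G/\Gamma$, with $G$ a connected, simply connected nilpotent Lie group and $\Gamma$ a lattice.

\begin{definition}\label{nilorbit}
A \emph{periodic nil-orbit} on $F^n$ is a map $\xi(x)=\operatorname{st}(g(x)\Gamma)$ into a standard nilmanifold, where $g:{}^*\Z^n\to{}^*G$, the map $\log g$ is a polynomial of standard degree, and $g(x+pz)\,{}^*\Gamma=g(x)\,{}^*\Gamma$ for all $x,z$. The $\sigma$-algebra generated by all such maps is $\N(F^n)$.
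\end{definition}

Such a $g$ is a polynomial sequence for the filtration obtained by repeating each term of the lower central series sufficiently often. The class is closed under forming tuples and under composition with polynomial maps between $F$-spaces.

\begin{lemma}\label{inverse}
We have $\E(f|\N(F^n))\ne0$ if and only if some Gowers norm of $f$ is positive.
\end{lemma}

\begin{proof}
We use the Green--Tao--Ziegler theorem \cite{gtz}: a function on $[N]$, bounded by $1$ and with $U^s[N]$ norm at least $\delta$, has correlation $\gg_{s,\delta}1$ with a sequence $\Psi(a^nb\Gamma)$, where $G/\Gamma$ comes from a finite list depending on $s,\delta$, and $\Psi$ has Lipschitz norm $O_{s,\delta}(1)$. We also use its converse, that correlation with a polynomial nilsequence of bounded complexity forces a large Gowers norm. The proof of this in \cite[Appendix G]{gtz4} applies in any number of variables.

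Cut $F^n$ into finitely many boxes of side at most $p/3$. Additive quadruples modulo $p$ in such a box are additive quadruples of integers. If $f$ correlates with a continuous function of a periodic nil-orbit, it does so on some box $I$, and then $f1_I$ has a positive Gowers norm. Approximating $1_I$ by trigonometric polynomials gives the same for $f$.

Conversely, if $f$ has a positive Gowers norm, so does some $f1_I$. After a translation, $I\subseteq[0,p/3]^n$. The map $x\mapsto\sum_jx_jp^{j-1}$ is a Freiman isomorphism from $I$ into $[0,p^n)$. So $f1_I$ correlates with $\Psi(g(x)\Gamma)$, where $g$ is a polynomial map on ${}^*\R^n$ for the lower central series of $G$.

We make this sequence periodic by a construction of Manners \cite{manners}. Let $\mathcal G$ be the group of polynomial maps $\R^n\to G$ for that filtration, and let $\Gamma_{\mathcal G}$ be the lattice of those that send $\Z^n$ into $\Gamma$. Form $\tilde G=\mathcal G\rtimes\R^n$, with $T^{-u}hT^u=h(\cdot+u)$, and $\tilde\Gamma=\Gamma_{\mathcal G}\rtimes\Z^n$. Shifts act unipotently, so $\tilde G/\tilde\Gamma$ is a nilmanifold. The map
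$$\tilde g(x)=g(p\,\cdot)\,T^{x/p}=T^{x/p}\,g(p\cdot{}+x)$$
defines a periodic nil-orbit. Take a continuous $\chi$ supported in $(-\frac12,\frac12)^n$ and equal to $1$ on $[0,\frac13]^n$. For $u\in[-\frac12,\frac12]^n$ put $\tilde\Psi(T^uh\tilde\Gamma)=\chi(u)\Psi(h(0)\Gamma)$. This is a continuous function, and $\tilde\Psi(\tilde g(x)\tilde\Gamma)=\Psi(g(x)\Gamma)$ on $I$. As $1_I$ is also $\N(F^n)$-measurable up to a null set, the claim follows.
\end{proof}

The last lemma is a version of an equidistribution result of Candela and Sisask \cite{cs}.

\begin{lemma}\label{equi}
Let $\xi:F^n\to G/\Gamma$ be a periodic nil-orbit. There is a closed orbit $Y$ of a closed connected subgroup of $G$ such that $\xi$ sends Loeb measure to the invariant measure on $Y$, and $\xi(x)\in Y$ for every $x$.
\end{lemma}

\begin{proof}
Apply the Green--Tao factorisation theorem \cite[Theorem 10.2]{gt}, in the limit form of \cite[Appendix D]{gtz}, on $[0,N]^n$ with $N=p^2$. It gives $g=g_{\rm sm}\,g'\,g_{\rm rat}$ with the following properties. The factor $g_{\rm sm}$ is bounded and $O(1/N)$-Lipschitz. The sequence $g_{\rm rat}(x)\Gamma$ has a standard period $q$ and takes standard rational values. The factor $g'$ takes values in a standard connected rational subgroup $G'$, and is equidistributed in $G'/(G'\cap\Gamma)$ along every product of progressions of positive density. By the equidistribution criterion in \cite{gt}, the last property persists for commensurable lattices.

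Put $a=\operatorname{st}g_{\rm sm}(0)$ and $Y=aG'g_{\rm rat}(0)\Gamma$. This is a closed orbit of $aG'a^{-1}$. For standard $\tau>0$ let $R=q\,{}^*\Z^n\cap[0,\tau N]^n$. On $R$, the map $\xi$ is within $O(\tau)$ of a map that takes values in $Y$ and is equidistributed there. Since $q$ is coprime to $p$ and $\tau N/pq$ is unbounded, $R$ covers every residue class modulo $p$, with asymptotically equal multiplicities. Both assertions follow on letting $\tau\to0$.
\end{proof}

\section{Connection with density theorems}

As in the linear case, removal implies a density theorem.

\begin{corollary}
Take a pattern and a prime as in Theorem \ref{main} or Theorem \ref{nondeg}, and suppose that $P_1(y_0)=\dots=P_k(y_0)$ for some $y_0\in\F_p^m$. If $A\subseteq\F_p^d$ has more than $k\eps p^d$ elements, then $\Lambda(A,\dots,A)$ exceeds the threshold in that theorem.
\end{corollary}

\begin{proof}
After deleting at most $\eps p^d$ points from each of $k$ copies of $A$, some point survives in all of them. It gives a copy of the pattern with $y=y_0$.
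\end{proof}

For these patterns, then, the prime field form of the Bergelson--Leibman theorem follows from hypergraph removal together with the inverse theorem for the Gowers norms. No colouring theorem is used, and the lower bound does not depend on the polynomials.

\begin{remark}\label{open}
We expect a removal lemma to hold for every polynomial pattern, but have not proved one. Proposition \ref{rough} and Section \ref{model} apply for all $k$. The difficulty is that Proposition \ref{char} has no equally simple analogue. On four vertices, the phases in Example \ref{parabola} can be multiplied by an arbitrary function of the fourth vertex. Thus one meets nilsequences whose coefficients vary from fibre to fibre, in several directions at once, and these do not come from a single nilmanifold. Over the integers one would also need a substitute for the induction on subspaces in Proposition \ref{rough}.
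\end{remark}

\end{document}
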